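\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Flb}{\overline{\mathbf{F}}_l}
\newcommand{\Qlb}{\overline{\mathbf{Q}}_l}
\newcommand{\Zlb}{\overline{\mathbf{Z}}_l}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wv}{{\widetilde{v}}}
\newcommand{\rb}{\overline{r}}
\newcommand{\sbar}{\overline{s}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
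\newcommand{\Un}{\mathrm{U}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\nInd}{n-Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\Art}{Art}

\begin{document}

\title[Ihara's lemma at the coefficient prime]{Ihara's lemma at the coefficient prime for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We patch the restrictions to $\Un(n-1)$ of mod $l$ automorphic forms on $\Un(n)$ to prove Ihara's lemma at the $l$-adic places, in every rank $n \leq l/2$. We deduce a level-raising theorem at $l$.
\end{abstract}
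\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} Consider a mod $l$ automorphic form on a definite unitary group in two variables over a totally real field $F$, and a place $v$ at which the group becomes $\GL_2(F_v)$. By strong approximation, the form can be invariant under $\SL_2(F_v)$ only if it is Eisenstein. This is the version of Ihara's lemma with which Diamond and Taylor \cite{DT94}, following Ribet \cite{Rib84}, raise the level at $v$. Its proof works whether or not $v$ divides $l$.

In $n$ variables, and for $v \nmid l$, Clozel, Harris and Taylor \cite{CHT08} conjectured that each irreducible $\GL_n(F_v)$-submodule of a non-Eisenstein space of mod $l$ forms has a Whittaker model. Cases of this are proved in \cite{Tho14, Yan}. Anastassiades and Thorne \cite{AT} work instead on an inner form which has relative rank one at $v$. There strong approximation applies again, and this lets them raise the level even when the residual Galois representation is reducible. All of these results concern places $v \nmid l$.

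The subject of this paper is the case $v \mid l$. Whittaker models are then unavailable, but Herzig's classification \cite[Theorem 1.1]{Her11} indicates what to expect. Let $K / \bQ_l$ be a finite extension. Each irreducible admissible representation of $\GL_n(K)$ over $\Flb$ has a unique expression
\begin{equation}\label{eqn_herzig}
\Ind_{P^-}^{\GL_n(K)} \sigma_1 \otimes \dots \otimes \sigma_r,
\end{equation}
in which $\sigma_i$ is either a supersingular representation of $\GL_{n_i}(K)$ with $n_i > 1$, or a twist $\Sp_{Q_i} \otimes (\eta_i \circ \det)$ of a generalized Steinberg representation, adjacent characters $\eta_i$ being distinct. We call (\ref{eqn_herzig}) \emph{non-degenerate} if every $\Sp_{Q_i}$ which appears is the Steinberg representation itself. For $n = 2$ this excludes exactly the characters. Ihara's lemma at $l$ is the assertion that degenerate representations do not occur as submodules of a non-Eisenstein space of mod $l$ forms.

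Degenerate representations arise at the Hecke eigenvalues which satisfy the level-raising congruence at $v$. These are the eigenvalues left out of the change of weight theorem of \cite[\S 6]{Her11}, and out of the descriptions of the ordinary part of mod $l$ cohomology in \cite{BrH15, Enn}. Automorphy lifting theorems can be used to change the local behaviour of a form at $l$ (see for example \cite{GG12}), but they do not say which representations are submodules. We know of no earlier proof of Ihara's lemma at $l$ for general $n$.

\textbf{The results of this paper.} Let $E / F$ be a CM quadratic extension, unramified at all finite places, in which the $l$-adic places of $F$ split. Let $n \geq 2$, and let $G = \Un(n)$ be the unitary group over $\cO_F$ of the form $\sum_{i=1}^n x_i x_i^c$. We write $\cA$ for the space of locally constant functions $G(F) \backslash G(\bA_F^\infty) \to \Flb$.

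Fix an $l$-adic place $v = \wv \wv^c$ of $F$, so that $G(F_v) = \GL_n(E_\wv)$. Let $T$ be a finite set of places of $F$, split in $E$ and including those above $l$, and let $\fK^v = \prod_{x \neq v} \fK_x$ be an open compact subgroup of $G(\bA_F^{\infty, v})$ with $\fK_x = G(\cO_{F_x})$ for $x \notin T$. To each maximal ideal $\fm$ in the support of $\cA^{\fK^v}$, for the Hecke algebra at the split places outside $T$, is attached a semisimple representation $\rb_\fm : G_E \to \GL_n(\Flb)$. We say that $\rb_\fm$ is \emph{generic} if, for some $g \in G_E$, the eigenvalues $\alpha_1, \dots, \alpha_n$ of $\rb_\fm(g)$ satisfy
\[ \alpha_i / \alpha_j \neq \overline{\epsilon}(g) \quad \text{for all } i \neq j. \]
For instance, this holds if some element of $\rb_\fm(G_{E(\zeta_l)})$ has distinct eigenvalues, or if $\zeta_l$ does not lie in the field cut out by $\ad \rb_\fm$. The constant functions show that a condition of this kind is needed. The following is a consequence of our main result, Theorem \ref{thm_ihara}.

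\begin{theorem}\label{intro_ihara}
Suppose that $l \geq 2n$, that $\zeta_l \notin E$, and that $\rb_\fm$ is generic. Then every irreducible $\GL_n(E_\wv)$-submodule of $\cA^{\fK^v}_\fm$ is non-degenerate.
\end{theorem}

The representation $\rb_\fm$ may be reducible. Nothing is assumed about its restriction to $G_{E_\wv}$, about the field $E_\wv$, or about the level at the places of $T$. As in the classical case, the theorem leads to congruences. The next result is stated more precisely as Theorem \ref{thm_level_raising}.

\begin{theorem}\label{intro_level_raising}
Suppose that $l \geq 2n$ and $\zeta_l \notin E$. Let $\pi$ be an automorphic representation of $G(\bA_F)$, trivial at infinity and spherical at the inert places, such that:
\begin{enumerate}
\item $\rb_\iota(\pi)$ is generic.
\item $\pi_v$ is unramified and ordinary, and two consecutive unit roots of $\pi_v$ are congruent: $\mu_i \equiv \mu_{i+1} \bmod \fm_{\Zlb}$.
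\end{enumerate}
Then there is an automorphic representation $\pi'$ of $G(\bA_F)$, trivial at infinity, such that:
\begin{enumerate}
\item $\rb_\iota(\pi') \cong \rb_\iota(\pi)$.
\item $\pi'_v$ is ordinary and Iwahori-spherical but ramified, and $\mu'_i = \mu'_{i+1}$.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{intro_ihara} by restricting automorphic forms to $H = \Un(n-1)$. A degenerate submodule contains a form $\varphi$ satisfying a relation $U_b \varphi = c U_a \varphi$, where $a < b$ and the $U_j$ are Iwahori Hecke operators of $H(F_v)$. The relation is not homogeneous, so it conflicts with twisting by characters of $l$-power order. This would give a contradiction if $U_b$ were invertible on $\varphi|_H$. The difficulty peculiar to $v \mid l$ is that $U_b$ may instead be nilpotent on every restriction of $\varphi$. We get around it by comparing orders of nilpotence:
\begin{itemize}
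\item No power of $U_b$ kills $\varphi$ itself. So, given $B$, strong approximation provides a translate of $\varphi$ whose restriction is not killed by $U_b^B$.
\item A norm relation lifts this restriction to a Taylor--Wiles patched module $M_\infty$ for $H$. Twisting shows that some power of $U_b$ kills the lift.
\item There is a single $B$, independent of the level and of the residual representation on $H$, such that $U_b^B$ kills all the $U_b$-power torsion of $M_\infty$ mod $l$. The reason is that $M_\infty$ is Cohen--Macaulay and that the semistable Emerton--Gee stacks are of finite type.
\end{itemize}
All the patching takes place on $H$, where a type at an auxiliary place forces the residual image to be large. This is why so little is required of $\rb_\fm$. It is also the source of the conditions $l \geq 2n$ and $\zeta_l \notin E$, which we have not been able to remove. We note too that Theorem \ref{intro_level_raising} does not assert that $\pi'_v$ is the full Steinberg representation.

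\textbf{Organization of this paper.} The local results we need about restriction from $\GL_n$ to $\GL_{n-1}$ are collected in \S \ref{sec_local}. The uniform bound on nilpotence is the subject of \S \ref{sec_patching}, which involves only the group $H$. Ihara's lemma is proved in \S \ref{sec_ihara}, and applied to level-raising in \S \ref{sec_congruences}.

\textbf{Acknowledgements.} Several ideas here are borrowed. Lemma \ref{lem_norm_relation} is a tame norm relation, in the representation-theoretic style of \cite{LSZ22}. Euler systems for $\GL_2$ are patched in \cite{Swe}. Manning and Shotton \cite{MS21} used patching, in a different way, to prove Ihara's lemma for Shimura curves. Forcing large image by means of an inertial type goes back to \cite{KW09}. The argument of \S \ref{sec_congruences} is Ribet's, in the form given in \cite[\S 4]{AT}.

\textbf{Notation.} We write $G_K$ for the absolute Galois group of a field $K$, $\epsilon$ for the $l$-adic cyclotomic character, and $\Frob_w$ for a geometric Frobenius element. We fix an isomorphism $\iota : \Qlb \to \bC$ and use it to identify these two fields. The local Langlands correspondence $\rec^T$ has the Tate normalization, as in \cite{AT}. Induction is unnormalized unless written $\nInd$.

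If $K$ is a non-archimedean local field, with uniformizer $\varpi$ and residue field of size $q$, then $I_m \subset \GL_m(\cO_K)$ is the upper-triangular Iwahori subgroup and $I_m^1$ is its pro-unipotent radical. For $0 \leq j \leq m$ we set $t_j = \diag(\varpi, \dots, \varpi, 1, \dots, 1)$, with $j$ entries equal to $\varpi$, and
\[ U_j = [I_m^1 t_j I_m^1], \qquad T^j = [\GL_m(\cO_K) t_j \GL_m(\cO_K)]. \]
The Hecke polynomial is $P_m(X) = \sum_{j=0}^m (-1)^j q^{j(j-1)/2} T^j X^{m-j}$.

Places of $F$ are called split or inert according to their behaviour in $E$. A place $w$ of $E$ above a split place $x$ identifies $\Un(m)(F_x)$ with $\GL_m(E_w)$. Let $\tau$ be an automorphic representation of $\Un(m)(\bA_F)$ which is trivial at infinity. Its base change to $\GL_m(\bA_E)$ is an isobaric sum of discrete representations \cite[Corollaire 5.3]{Lab11}, so it has a semisimple Galois representation $r_\iota(\tau) : G_E \to \GL_m(\Qlb)$. This is de Rham, with Hodge--Tate weights $0, \dots, m-1$, and unramified wherever $\tau$ is. At each place $w$ above a split place $x$, including when $w \mid l$, we have $\WD(r_\iota(\tau)|_{G_{E_w}})^{ss} \cong \rec^T(\tau_x)^{ss}$ (see \cite{Car12, Car14}).

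\section{Recollections on representations of $\GL_n$}\label{sec_local}

Let $K / \bQ_p$ be a finite extension, let $m = n-1$, and embed $\GL_m(K)$ in $\GL_n(K)$ by $h \mapsto \diag(h, 1)$. We assume $l$ odd.

We first take $p \neq l$. Let $\cW = W(\Flb)$, and fix a character $\psi : K \to \cW^\times$ which is trivial on $\varpi \cO_K$ but not on $\cO_K$. Let $\Gamma_j = \cInd_{N}^{\GL_j(K)} \psi$ be the Gelfand--Graev representation, $N$ being the group of upper unipotent matrices. Any smooth $\cW[\GL_n(K)]$-module $\pi$ has a Bernstein--Zelevinsky filtration $\pi = \pi_1 \supset \dots \supset \pi_n \supset \pi_{n+1} = 0$ by $\GL_m(K)$-submodules, with
\begin{equation}\label{eqn_BZ}
\pi_j / \pi_{j+1} \cong \nInd_{\GL_{n-j} \times \GL_{j-1}}^{\GL_m} \big( |\det|^{1/2} \pi^{(j)} \otimes \Gamma_{j-1} \big).
\end{equation}
The derivatives $\pi \mapsto \pi^{(j)}$ are exact and commute with extension of scalars (see \cite[III.1]{Vig96} or \cite[\S 3.1]{EH14}).

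Let $\cH_n$ and $\cH_m$ be the spherical Hecke algebras over $\bZ_l$, and let $\rho \in \cH_n \otimes \cH_m$ be the resultant of $q^{-n} P_n(qX)$ and $P_m(X)$. An element of $\cH_n \otimes \cH_m$ may be applied to a $\GL_n(\cO_K)$-fixed vector, by letting $\cH_n$ act first.

\begin{lemma}\label{lem_norm_relation}
Let $V_1 \subset V_0$ be open subgroups of $\GL_m(\cO_K)$. Let $\pi$ be a smooth $\cW[\GL_n(K)]$-module generated by a $\GL_n(\cO_K)$-fixed vector $f$. Then there exists $f_1 \in \pi^{V_1}$ such that $\sum_{g \in V_0 / V_1} g f_1 = \rho^m f$.
\end{lemma}

\begin{proof}
We may take $\pi = \cInd_{\GL_n(\cO_K)}^{\GL_n(K)} \cW$, with its tautological generator $f$. We claim that $\rho^m f \in \pi_n$. By exactness of the derivatives, $\pi / \pi_n$ is torsion-free, so we may check this over an algebraically closed field of characteristic $0$.

There $\cH_n = \End_{\GL_n(K)}(\pi)$ acts through the Bernstein centre. The derivative $\pi^{(j)}$ is a quotient of a Jacquet module, and on it $P_n(X)$ factors through the Bernstein centres of $\GL_{n-j}(K)$ and $\GL_j(K)$. On the $\GL_m(\cO_K)$-invariants of (\ref{eqn_BZ}), the polynomial $P_m(X)$ factors similarly, by the Satake transform. Comparing the normalizations, we find that on these invariants $q^{-n} P_n(qX)$ and $P_m(X)$ have a common monic factor of degree $n-j$, namely the one coming from $\GL_{n-j}(K)$. Therefore $\rho$ kills these invariants for $j = 1, \dots, m$, and the claim follows.

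Now $\pi_n \cong \Gamma_m \otimes \pi^{(n)}$ is a space of $(N, \psi)$-equivariant functions on $\GL_m(K)$, compactly supported modulo $N$. A $V_0$-invariant function $\phi$ supported on one double coset $N g V_0$ is the trace of the $V_1$-invariant function
\[ [g^{-1} N g \cap V_0 : g^{-1} N g \cap V_1]^{-1} \, \phi|_{N g V_1}, \]
where the index is a power of $p$. So every element of $\pi_n^{V_0}$ is a trace.
\end{proof}

For $m \geq 2$, let $\theta_0$ be the character $g \mapsto \psi(g_{1,2} + \dots + g_{m-1,m} + \varpi^{-1} g_{m,1})$ of $I_m^1$; for $m = 1$, let $\theta_0 = 1$. Choose a smooth character $\eta$ of $1 + \varpi \cO_K$ of order greater than $n^2$, and set $\theta = \theta_0 \cdot (\eta \circ \det)$. Since $\theta$ has $p$-power order, we can regard it as taking values in either $\Flb$ or $\Qlb$.

\begin{lemma}\label{lem_type}
\begin{enumerate}
\item Let $\pi$ be a smooth $\Flb[\GL_n(K)]$-module generated by a non-zero spherical eigenvector, on which $P_n(X) = \prod_i (X - \alpha_i)$. Suppose that $\alpha_i / \alpha_j \neq q$ for all $i \neq j$. Then $\pi$ contains a non-zero vector on which $I_m^1$ acts by $\theta$.
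\item Let $\tau$ be an irreducible admissible $\Qlb[\GL_m(K)]$-module containing $\theta$, and let $s : G_K \to \GL_m(\Qlb)$ satisfy $\WD(s)^{ss} \cong \rec^T(\tau)^{ss}$. Then $\sbar|_{G_{K'}}$ is irreducible for each finite unramified extension $K' / K$. Moreover, some element of the wild inertia group acts in $\sbar$ as a scalar of order greater than $n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first part, an irreducible quotient of $\pi$ is spherical, so is a subquotient of the unramified principal series with the given Hecke polynomial. That representation is irreducible and has a Whittaker model \cite[III.1]{Vig96}. Hence $\pi^{(n)} \neq 0$, and $\pi$ contains $\Gamma_m$. The function $x g \mapsto \psi(x) \theta_0(g)$, supported on $N I_m^1$, is a $\theta_0$-eigenvector in $\Gamma_m$, and $\Gamma_m$ is isomorphic to each of its character twists.

In the second part, the case $m = 1$ is class field theory, so let $m \geq 2$. Twisting $\tau$ by an extension of $\eta^{-1}$ gives an epipelagic supercuspidal representation, whose parameter is irreducible of Swan conductor $1$ \cite{BuH14}. All of its slopes therefore equal $1/m$, and the same is true of its reduction modulo $l$ and of the restriction of this to $G_{K'}$. A constituent of dimension $d$ has Swan conductor $d/m$, which must be an integer, so $d = m$. Finally, as $1/m < 1$, the ramification group $G_K^1$ acts in $\sbar$ through the scalar $\eta \circ \Art_K^{-1}$.
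\end{proof}

For the rest of this section we take $p = l$, and representations are over $\Flb$. A \emph{degenerate pair} $(P, \sigma)$ consists of a parabolic subgroup $P = MN$ of $\GL_n(K)$ and an irreducible admissible representation $\sigma$ of $M$, on which one of the factors $\GL_d(K)$ of $M$, with $d \geq 2$, acts by a character. We write $P^-$ for the opposite parabolic subgroup.

\begin{lemma}\label{lem_relation}
Let $(P, \sigma)$ be a degenerate pair, and let $\pi = \Ind_{P^-}^{\GL_n(K)} \sigma$. Then there are integers $0 \leq a < b \leq m$, a scalar $c \in \Flb^\times$ and a vector $\phi \in \pi$ with the following properties, where the $U_j$ are the Hecke operators of $\GL_m(K)$:
\begin{enumerate}
\item $I_m$ acts on $\phi$ by a character.
\item $U_b \phi = c U_a \phi$.
\item For each $e \geq 0$, the vector $U_b^e \phi$ generates $\pi$ as a $\GL_n(K)$-module.
\end{enumerate}
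\end{lemma}

\begin{proof}
We may assume that $P$ is standard. Let the given factor of $M$ occupy the rows $a+1, \dots, b+1$. After conjugating by a permutation matrix, we may replace $\GL_m(K)$ by the subgroup which fixes the basis vector $e_{b+1}$ and preserves the span of the others. Its Iwahori subgroup lies in $I_n$, and for $j \leq b$ its element $t_j$ is the element $t_j$ of $\GL_n(K)$.

For a compact open subset $Y \subset N$ and $y \in \sigma$, let $[Y, y] \in \pi$ be the function supported on $P^- Y$ which equals $y$ on $Y$. Then $x [Y, y] = [Y x^{-1}, y]$ for $x \in N$, and $g [Y, y] = [g Y g^{-1}, g y]$ for $g \in M$. Let $N_0 = N(\cO_K)$, choose a non-zero eigenvector $y \in \sigma$ for $I_n \cap M$, and set $\phi = [N_0, y]$. By the Iwahori decomposition $\phi$ is an eigenvector for $I_n$, which gives (1).

Let $X_e \subset N_0$ be the subgroup fixing $e_{b+1}$ modulo $\varpi^e$. For $j \in \{ a, b \}$, the element $t_j$ acts on $\sigma$ by a scalar $c_j$. Let $N_j$ be the unipotent radical of the standard parabolic subgroup of $\GL_m$ of type $(j, m-j)$. An element of $N$ has no off-diagonal entries in column $b+1$ except in the first $a$ rows. It follows that $X_e$ contains both $N_j(\cO_K)$ and $t_j^e N_0 t_j^{-e}$, and that the latter has index $q^{ej(m-j)}$. So $N_j(\cO_K) / t_j^e N_j(\cO_K) t_j^{-e}$ is a set of coset representatives, and
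\[ U_j^e \phi = \sum_{x \in N_j(\cO_K) / t_j^e N_j(\cO_K) t_j^{-e}} x t_j^e \phi = c_j^e [X_e, y]. \]
Taking $e = 1$ gives (2).

A sum of translates of $[X_e, y]$ equals $\phi$, so for (3) we need only consider the submodule $\pi'$ generated by $\phi$. The set of $y' \in \sigma$ such that $[N', y'] \in \pi'$ for every compact open subgroup $N' \subset N$ is stable under $M$. It contains $y$, because the centre of $M$ contracts $N_0$ and acts on $\sigma$ by scalars. So it is all of $\sigma$, and $\pi'$ contains every function supported on the open cell $P^- N$. The translates of these functions span $\pi$.
\end{proof}

We will also use the functor $\Ord_P$ of ordinary parts. It preserves admissibility, and for admissible representations there is an adjunction
\[ \Hom_{\GL_n(K)}(\Ind_{P^-}^{\GL_n(K)} \sigma, \pi) \cong \Hom_M(\sigma, \Ord_P \pi) \]
(see \cite[Theorems 3.3.3 and 4.4.6]{Eme10}, and \cite{Vig16} for general coefficient fields).

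\begin{lemma}\label{lem_degenerate}
Let $\pi$ be an admissible representation of $\GL_n(K)$ which receives no non-zero map from $\Ind_{P^-}^{\GL_n(K)} \sigma$, for any degenerate pair $(P, \sigma)$. Then:
\begin{enumerate}
\item Each irreducible submodule of $\pi$ is non-degenerate.
\item For each parabolic subgroup $P = MN$ and each factor $\GL_d(K)$ of $M$ with $d \geq 2$, we have $(\Ord_P \pi)^{\SL_d(K)} = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation $\Sp_Q$ is a quotient of $\Ind_{Q^-} 1$, and is the Steinberg representation when $Q$ is the Borel subgroup. By exactness and transitivity of induction, a degenerate representation is therefore a quotient of one induced from a degenerate pair. This proves (1). If the space in (2) were non-zero then, being an admissible representation of $M$, it would have an irreducible submodule $\sigma$. By Schur's lemma $(P, \sigma)$ would be a degenerate pair, and the adjunction would contradict the hypothesis.
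\end{proof}

\section{The Taylor--Wiles method}\label{sec_patching}

In this section we give a criterion for a mod $l$ form on $H = \Un(m)$ to be killed by a bounded power of $U_b$. We keep $E$, $F$ and $v$ as in the introduction, and assume that $l \geq 2(m+1)$ and $\zeta_l \notin E$.

\subsection{Statements}\label{sec_statements}

Fix the ring of integers $\cO_0$ of a finite extension of $\bQ_l$ which contains the image of every embedding of $E$ in $\Qlb$, and a uniformizer $\lambda$. We write $\cO$ for a finite \emph{unramified} extension of $\cO_0$, to be enlarged as necessary, and $k = \cO / \lambda$. Consider the following data:
\begin{itemize}
\item A finite set $S$ of split places of $F$, including those above $l$.
\item An open compact subgroup $V = \prod_x V_x \subset H(\bA_F^\infty)$, with $V_v = I_m$ and with $V_x = H(\cO_{F_x})$ for $x \notin S$. We require $V$ to be sufficiently small, in the sense that some $V_x$ is torsion-free.
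\item A smooth character $\theta = \prod_{x \in S} \theta_x : V \to \cO^\times$ of order prime to $l$.
\end{itemize}
For an open subgroup $V' \subset V$ and an $\cO$-algebra $R$, let $A(V', R)$ be the module of functions $H(F) \backslash H(\bA_F^\infty) \to R$ on which $V'$ acts by $\theta$. It is finite free over $R$, and equals $A(V', \cO) \otimes_\cO R$.

Let $\bT^S$ be the Hecke algebra of $H$, over $\cO$, at the split places outside $S$. Let $\fn \subset \bT^S$ be a maximal ideal in the support of $A(V, k)$, with Galois representation $\sbar : G_E \to \GL_m(k)$. We take $k$ to contain all the eigenvalues of all elements of $\sbar(G_E)$, and we make the assumption:
\begin{equation}\label{eqn_irreducible}
\sbar|_{G_{E(\zeta_l)}} \text{ is absolutely irreducible.}
\end{equation}
Then $\sbar(G_{E(\zeta_l)})$ is adequate \cite[Appendix, Theorem 9]{Tho12}. The polarization of $\sbar$ makes $\ad \sbar$ a $G_{F,S}$-module \cite[\S 2.1]{CHT08}.

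A \emph{Taylor--Wiles datum of level $N$} is a finite set $Q$ of places of $E$, lying above distinct split places outside $S$, together with an eigenvalue $\alpha_w$ of $\sbar(\Frob_w)$ for each $w \in Q$, such that:
\begin{itemize}
\item $q_w \equiv 1 \bmod l^N$, and $\sbar(\Frob_w)$ is scalar on its generalized $\alpha_w$-eigenspace.
\item If $e_w$ denotes the projector onto this eigenspace, then the map
\[ H^1(G_{F,S}, \ad \sbar(1)) \to k^Q, \qquad \xi \mapsto (\tr e_w \xi(\Frob_w))_{w \in Q} \]
is injective.
\end{itemize}
Such a datum determines open subgroups $V_1(Q) \subset V_0(Q) \subset V$, which are products of local factors and agree with $V$ away from $Q$. The group $\Delta_Q = V_0(Q) / V_1(Q)$ is the maximal $l$-power quotient of $\prod_{w \in Q} k(w)^\times$. We write $\tr$ for the trace from $V_1(Q)$ to $V_0(Q)$. At these levels, a subscript $\fn$ refers to the Hecke operators away from $Q$; at level $V$, omitting these operators does not change the localization, by the Chebotarev density theorem.

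We use the following facts. They are \cite[Proposition 4.4]{Tho12} (with \cite[Proposition 7.1]{Tho17}) and its proof, and the constructions in the proof of \cite[Theorem 6.8]{Tho12}. The character $\theta$ is harmless, since $A(V, \cO)$ is cut out from the forms of level $\ker \theta$ by an idempotent supported at $S$.
\begin{enumerate}
\item[(T1)] There is an integer $h$ such that Taylor--Wiles data with $\# Q = h$ exist at every level $N$.
\item[(T2)] For any such datum, the ring $R_Q^\square$ of polarized deformations of $\sbar$, with no condition at $S$, with framings at $S$ and with the Taylor--Wiles condition at $Q$, is topologically generated over the completed tensor product of the local lifting rings at $S$ by $g = h - [F : \bQ] m(m-1)/2$ elements.
\item[(T3)] There is a finite free $\cO[\Delta_Q]$-module $M_Q$, the image of a Hecke operator at $Q$ on $A(V_1(Q), \cO)_\fn$, with maps
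\[ A(V_1(Q), \cO)_\fn \xrightarrow{p_Q} M_Q \xrightarrow{t_Q} A(V, \cO)_\fn \]
which commute with the Hecke operators away from $Q$. The map $t_Q$ identifies its target with the $\Delta_Q$-coinvariants of $M_Q$. If $f$ has coefficients in $\cO$ or $k$, and $\tr f$ has level $V$, then $t_Q p_Q f = \tr f$.
\item[(T4)] Let $\Lambda$ be the power series ring over $\cO$ in the $m^2 \# S$ framing variables. Then $R_Q^\square$ is a $\Lambda[\Delta_Q]$-algebra, and acts compatibly on $M_Q^\square = M_Q \otimes_\cO \Lambda$ by means of the Galois representation with values in the Hecke algebra.
\end{enumerate}

\begin{proposition}\label{prop_uniform}
There is an integer $B$, depending only on $m$, $E$ and $\cO_0$, with the following property. Let $S$, $V$, $\theta$, $\fn$ be as above, and let $(Q_N)_{N \geq 1}$ be Taylor--Wiles data of level $N$ and size $h$. Let $0 \leq a < b \leq m$, let $c \in k$, and set $z = U_b - c U_a$. Suppose that $f \in A(V, k)_\fn$, and that for each $N$ there is an element $f_N \in A(V_1(Q_N), k)_\fn$ such that:
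\begin{enumerate}
\item $\tr f_N = \rho_N f$, for some $\rho_N \in \bT^S - \fn$.
\item For each $j \geq 1$ there exists $y \in A(V_1(Q_N), k)_\fn$ with $U_b^j f_N = z^j y$ and $z^{j+1} y = 0$.
\end{enumerate}
Then $U_b^B f = 0$.
\end{proposition}

\subsection{Nilpotence on patched modules}

The proof of Proposition \ref{prop_uniform} rests on two lemmas. For a flat complete Noetherian local $\cO$-algebra $R$, let $e(R)$ be the largest length of a localization of $R / \lambda$ at a minimal prime.

\begin{lemma}\label{lem_algebra}
Let $R \to R_\infty$ be a flat local homomorphism of flat complete Noetherian local $\cO$-algebras, and let $M$ be an $\cO$-flat maximal Cohen--Macaulay $R_\infty$-module. Suppose that $U \in \End_{R_\infty}(M)$ satisfies, on $M[1/l]$, a monic polynomial of degree $D$ with coefficients in $R[1/l]$. Then any element of $M / \lambda$ which is killed by a power of $U$ is killed by $U^{D e(R)}$.
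\end{lemma}

\begin{proof}
The module $M / \lambda$ embeds in the sum of its localizations at its associated primes, so we may localize at one such prime $\mathfrak{P}$. It is a minimal prime of $R_\infty / \lambda$, because $M$ is maximal Cohen--Macaulay. By flatness it lies above a minimal prime $\mathfrak{q}$ of $R / \lambda$.

Let $C_j \subset \End(M_{\mathfrak{P}})$ be the $R_{\mathfrak{q}}$-span of $1, U, \dots, U^{j-1}$, and let $C = \bigcup_j C_j$. These modules have no $\lambda$-torsion. For $j \geq D$ the quotient $C_j / C_D$ is killed by a power of $l$, so has finite length. It follows that $C_j / \lambda$ and $C_D / \lambda$ have the same length, which is at most $D e(R)$. The same bound then holds for the direct limit $C / \lambda$. The chain of ideals $(U^j)$ in the ring $C / \lambda$ is thus constant from $j = D e(R)$ onwards. Since this ring acts on $(M / \lambda)_{\mathfrak{P}}$, the lemma follows.
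\end{proof}

An irreducible representation of $\GL_m(E_\wv)$ containing $(I_m, \theta_v)$ is a subquotient of a principal series, with a tame inertial type determined by $\theta_v$. Let $R_v$ be Kisin's reduced, $\cO$-flat quotient of the lifting ring of $\sbar|_{G_{E_\wv}}$ whose points are potentially semistable of this type, with Hodge--Tate weights $0, \dots, m-1$ \cite[Theorem 2.7.6]{Kis08}.

\begin{lemma}\label{lem_stack}
There is a bound $e(R_v) \leq e_0$, where $e_0$ depends only on $m$, $E$ and $\cO_0$.
\end{lemma}

\begin{proof}
There are finitely many choices of $v$ and $\theta_v$; fix one. Emerton and Gee construct an $l$-adic formal algebraic stack, flat and of finite type over $\cO_0$, whose versal rings at its finite type points are the rings $R_v$, as the residual representation of $G_{E_\wv}$ varies \cite[Proposition 4.8.10, Theorem 4.8.12]{EG23}. Choose a scheme $Y$ of finite type which is a smooth cover of its special fibre. Up to an extension of the residue field and the adjunction of power series variables, each ring $R_v / \lambda$ is a completed local ring of $Y$. These operations preserve the lengths at generic points, as does completion, since $Y$ is excellent. We may therefore take for $e_0$ the largest length of a local ring of $Y$ at a generic point.
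\end{proof}

We now prove Proposition \ref{prop_uniform}. For each $x \in S - \{ v \}$ we choose a reduced, $\cO$-flat quotient $R_x$ of the local lifting ring. If $x \nmid l$ we take the maximal one, which has dimension $1 + m^2$ \cite[\S 1.3]{BLGGT14}. If $x \mid l$ we take the quotient parametrizing lifts of Hodge--Tate weights $0, \dots, m-1$ which are semistable over a fixed finite extension, large enough in terms of $V_x$ and $\theta_x$. This ring, like $R_v$, has dimension $1 + m^2 + [F_x : \bQ_l] m(m-1)/2$ \cite[Theorem 3.3.4]{Kis08}. Set
\[ R_\infty = \big( \widehat{\textstyle\bigotimes}_{x \in S} R_x \big) [\![ X_1, \dots, X_g ]\!], \qquad S_\infty = \Lambda [\![ Y_1, \dots, Y_h ]\!]. \]
Then $R_\infty$ is flat over $R_v$, and $\dim R_\infty = \dim S_\infty$.

The Hecke algebra acting on $M_{Q_N}$ is reduced and $\cO$-flat. By local-global compatibility and (T2), we can therefore let $R_\infty$ act on $M_{Q_N}^\square$, compatibly with the local lifting rings, with the same image as $R^\square_{Q_N}$. We let $S_\infty$ act through a surjection onto $\Lambda[\Delta_{Q_N}]$. Fix a non-principal ultrafilter on the positive integers. Following \cite[\S 9]{Sch18}, let $M_\infty$ be the inverse limit, over the open ideals $\mathfrak{a} \subset S_\infty$, of the ultraproducts of the finite modules $M_{Q_N}^\square / \mathfrak{a}$. It is finite free over $S_\infty$, and $R_\infty$ acts on it with image containing that of $S_\infty$. It is thus a maximal Cohen--Macaulay $R_\infty$-module. The $U_j$ act on it $R_\infty$-linearly, and commute with the natural maps
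\[ \prod_N M_{Q_N} \to M_\infty \to A(V, \cO)_\fn, \]
whose composite sends $(x_N)_N$ to the limit of the $t_{Q_N} x_N$ along the ultrafilter.

Next we find a polynomial satisfied by $U_b$. Choose an element $\Phi$ of the Weil group of $E_\wv$ lifting $\Art(\varpi)$. If $\tau$ is an irreducible admissible $\Qlb[\GL_m(E_\wv)]$-module, then $\tau^{I_m^1}$ embeds in the Jacquet module of $\tau$ for the Borel subgroup. So it has dimension at most $m!$, and each eigenvalue of $U_b$ on it is an eigenvalue of $q_\wv^{-b(b-1)/2} \wedge^b \rec^T(\tau)(\Phi)$. The characteristic polynomial of this last operator is interpolated by a monic polynomial in $R_v[1/l][X]$, since $D_{\mathrm{pst}}$ is interpolated by a projective module over $R_v[1/l]$ \cite[Theorem 2.5.5, Proposition 2.7.2]{Kis08}. Let $\Psi$ be the $m!$-th power of this polynomial; its degree is at most $D = 2^m m!$. By local-global compatibility, $\Psi(U_b)$ vanishes on the specialization of $M_{Q_N}^\square$ at each $\Qlb$-point of $\Lambda$, hence on $M_{Q_N}^\square[1/l]$. Clearing denominators and passing to the limit, it vanishes on $M_\infty[1/l]$.

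Let $B = D e_0$. By Lemmas \ref{lem_algebra} and \ref{lem_stack}, $U_b^B$ kills all the $U_b$-power torsion in $M_\infty / \lambda$. Let $f_\infty \in M_\infty / \lambda$ be the image of $(p_{Q_N} f_N)_N$. As $M_\infty / \lambda$ is Noetherian, there is an integer $j$ such that $z^j$ and $z^{j+1}$ have the same kernel on it. Hypothesis (2), for this $j$, gives $y_\infty \in M_\infty / \lambda$ with $U_b^j f_\infty = z^j y_\infty$ and $z^{j+1} y_\infty = 0$. Therefore $U_b^j f_\infty = 0$, and so $U_b^B f_\infty = 0$. By hypothesis (1) and (T3), the image of $f_\infty$ in the finite module $A(V, k)_\fn$ is $\rho_N f$ for some $N$. Since $\rho_N$ is invertible there and commutes with $U_b$, we obtain $U_b^B f = 0$. \qed

\section{Ihara's lemma}\label{sec_ihara}

We return to the group $G = \Un(n)$ and to the notation $T$, $\fK^v$, $\fm$ of the introduction. Theorem \ref{intro_ihara} follows from the next result and the first part of Lemma \ref{lem_degenerate}.

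\begin{theorem}\label{thm_ihara}
Suppose that $l \geq 2n$, that $\zeta_l \notin E$, and that $\rb_\fm$ is generic. Then for every degenerate pair $(P, \sigma)$ for $\GL_n(E_\wv)$ we have
\[ \Hom_{\GL_n(E_\wv)} \big( \Ind_{P^-}^{\GL_n(E_\wv)} \sigma, \ \cA^{\fK^v}_\fm \big) = 0. \]
\end{theorem}

Let $m = n-1$, and let $H = \Un(m) \subset G$ be the stabilizer of the last basis vector. Strong approximation enters through the following lemma.

\begin{lemma}\label{lem_approximation}
Let $\Sigma$ be a finite set of places of $F$, and let $\varphi \in \cA$ be non-zero. Then $\varphi(g) \neq 0$ for some $g \in G(\bA_F^\infty)$ supported at finitely many split places outside $\Sigma$.
\end{lemma}

\begin{proof}
Let $J$ be an open subgroup fixing $\varphi$, and let $\varphi(g_0) \neq 0$. The subgroup $\Un(1) \subset G$ acting on the first coordinate splits the determinant. By Hilbert's Theorem 90, and because each ray class of $E$ contains infinitely many primes split over $F$, we can write $\det g_0 = d_1 d_2 d_3$, where $d_1 \in \Un(1)(F)$, $d_2$ is supported at a split place outside $\Sigma$, and $d_3 \in J$. Apply strong approximation for $\mathrm{SU}(n)$, at a split place $x \notin \Sigma$, to write $d_1^{-1} g_0 d_3^{-1} d_2^{-1} = \gamma g_x j$ with $\gamma \in G(F)$, $g_x \in G(F_x)$ and $j \in d_2 J d_2^{-1}$. Then $g_0 \in G(F) g_x d_2 J$, and we take $g = g_x d_2$.
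\end{proof}

The rest of this section is the proof of Theorem \ref{thm_ihara}. Write $\rb = \rb_\fm$ and $\pi = \Ind_{P^-}^{\GL_n(E_\wv)} \sigma$. Let $a$, $b$, $c$, $\phi$ be given by Lemma \ref{lem_relation}, let $\theta_v$ be the character by which $I_m$ acts on $\phi$, and set $z = U_b - c U_a$. Let $B$ be the integer of Proposition \ref{prop_uniform}. We suppose that the space of homomorphisms in the theorem is non-zero. It is finite-dimensional, as $\phi$ generates $\pi$, so it contains a non-zero element $\kappa$ which is killed by $\fm$.

We begin by constructing a form on $H$. Since $\rb$ is generic, there is a place $\widetilde{u}$ of $E$, above a split place $u \notin T$, such that no two of the $n$ eigenvalues of $\rb(\Frob_{\widetilde{u}})$ have ratio $q_{\widetilde{u}}$. Apply the first part of Lemma \ref{lem_type} to the $G(F_u)$-submodule of $\Hom_{G(F_v)}(\pi, \cA)$ generated by $\kappa$. This gives a non-zero element $\kappa'$ on which $I_m^1 \subset H(F_u)$ acts by the character of that lemma, which we call $\theta_u$. The form $U_b^B \kappa'(\phi)$ is non-zero, by the third part of Lemma \ref{lem_relation}. Apply Lemma \ref{lem_approximation} to it, with $\Sigma = \{ u, v \}$, and let $\varphi = g \cdot \kappa'(\phi)$ be the resulting translate.

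Let $S$ be a finite set of split places containing $T$, $u$, the support of $g$, and at least one further place. Then:
\begin{itemize}
\item $\varphi$ is fixed by $G(\cO_{F_x})$ for all $x \notin S$, and is an eigenvector, with the eigenvalues of $\fm$, for the Hecke operators of $G$ at the split places outside $S$.
\item $\varphi$ transforms by $\theta_u$ under $I_m^1 \subset H(F_u)$, and by $\theta_v$ under $I_m \subset H(F_v)$.
\item $z \varphi = 0$ and $(U_b^B \varphi)(1) \neq 0$.
\end{itemize}
Set $\theta = \theta_u \theta_v$, using Teichm\"uller lifts. Define $V$ by $V_u = I_m^1$, $V_v = I_m$, and by taking $V_x$ at the other places of $S$ to be torsion-free and to fix $\varphi$. Choose $\cO$ so that $k$ contains $c$, the values of $\varphi$ and $\theta$, and the eigenvalues of $\fm$. Then $\varphi|_H \in A(V, k)$, and $U_b^B \varphi|_H \neq 0$. So, after enlarging $\cO$, there is a maximal ideal $\fn \subset \bT^S$ such that the component $f \in A(V, k)_\fn$ of $\varphi|_H$ satisfies
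\begin{equation}\label{eqn_nonzero}
U_b^B f \neq 0.
\end{equation}
The representation $\sbar$ attached to $\fn$ is the reduction of $r_\iota(\tau)$, for an automorphic representation $\tau$ of $H(\bA_F)$ such that $\tau_u$ contains $\theta_u$. As $E(\zeta_l) / E$ is unramified at $\widetilde{u}$, the second part of Lemma \ref{lem_type} shows that (\ref{eqn_irreducible}) holds. It also provides an element $\delta$ of the wild inertia group at $\widetilde{u}$ such that $\sbar(\delta)$ is a scalar of order greater than $n^2$. Note that $\rb(\delta) = 1$, that $\epsilon(\delta) = 1$, and that $\delta$ lies in a pro-$p$ group with $p \neq l$. We will contradict (\ref{eqn_nonzero}) by verifying the hypotheses of Proposition \ref{prop_uniform}.

Call a place $w$ of $E$ \emph{good} if it lies above a split place outside $S$, if $q_w \equiv 1 \bmod l$, and if $\rb(\Frob_w)$ and $\sbar(\Frob_w)$ have no eigenvalue in common. Let $\rho_w \in \bT^S / \lambda$ be obtained from the resultant $\rho$ of \S \ref{sec_local} by replacing the Hecke operators of $G$ at $w$ with their eigenvalues modulo $\fm$. If $w$ is good, then $\rho_w \notin \fn$.

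\begin{lemma}\label{lem_good_places}
\begin{enumerate}
\item For each $N$ there is a Taylor--Wiles datum of level $N$ and size $h$ consisting of good places.
\item Let $\alpha \in E^\times$ have non-zero valuation at $\wv$, and let $e \geq 1$. Then there are infinitely many good places $w$ such that the order of $\alpha$ in $k(w)^\times$ is divisible by $l^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any datum $Q$ as in (T1), and let $w \in Q$. For some $j$, the matrices $\rb(\Frob_w \delta^j) = \rb(\Frob_w)$ and $\sbar(\Frob_w \delta^j)$ have no common eigenvalue, since at most $nm$ powers of the scalar $\sbar(\delta)$ have to be avoided. Multiplying by $\delta^j$ does not change the eigenprojectors of $\sbar(\Frob_w)$. Nor does it change the value of any cocycle in $\ad \sbar(1)$: the pro-$p$ group generated by $\delta$ acts trivially on this module, so the cocycle vanishes on it. By the Chebotarev density theorem we can replace $w$ by a place of degree one whose Frobenius is close to $\Frob_w \delta^j$. Doing so for each $w \in Q$ proves (1).

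For (2), let $\xi_\alpha : G_{E(\zeta_{l^\infty})} \to \bZ_l(1)$ be the Kummer homomorphism of $\alpha$. It is non-zero, because the class of $\alpha$ in $H^1(E, \bZ_l(1))$ has infinite order and restriction to $E(\zeta_{l^\infty})$ has finite kernel. Its image is therefore infinite, and there is an element $g \in G_{E(\zeta_{l^\infty})}$ with $\rb(g) = 1$, $\sbar(g) = 1$ and $\xi_\alpha(g) \neq 0$. Let $e'$ be the valuation of $\xi_\alpha(g \delta) = \xi_\alpha(g)$. A place $w$ of degree one whose Frobenius is close enough to $g \delta$ is good, satisfies $q_w \equiv 1 \bmod l^{e + e'}$, and is such that $\alpha$ is not an $l^{e'+1}$-th power in $k(w)$. It has the required property.
\end{proof}

Fix data $Q_N$ as in the first part of the lemma. Applying Lemma \ref{lem_norm_relation} at each place of $Q_N$ in turn, we find a form $\varphi_N$, a linear combination of translates of $\varphi$ at these places, on which $V_1(Q_N)$ acts by $\theta$ and which satisfies
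\[ \tr \varphi_N = \prod_{w \in Q_N} \rho_w^m \cdot \varphi. \]
Away from $Q_N$, it inherits from $\varphi$ the invariance and eigenvector properties listed above, and the relation $z \varphi_N = 0$. All of these identities are $k$-linear. After composing $\varphi_N$ with a $k$-linear retraction $\Flb \to k$, we may therefore assume that it takes values in $k$. Let $f_N \in A(V_1(Q_N), k)_\fn$ be the component of $\varphi_N|_H$. Then hypothesis (1) of Proposition \ref{prop_uniform} holds.

It remains to check hypothesis (2). Fix $N$ and $j$. For a good place $w$ away from $Q_N$, consider the finite abelian group
\[ C = \Un(1)(F) \backslash \Un(1)(\bA_F^\infty) / J_w, \]
where $J_w$ is the group of elements of $\Un(1)(\widehat{\cO}_F)$ which are congruent to $1$ modulo $w$. Let $\gamma \in C$ be the class of the uniformizer $\varpi \in E_\wv^\times = \Un(1)(F_v)$. A fixed power of this idele is the product of an element $\alpha \in \Un(1)(F)$ and an element of $\Un(1)(\widehat{\cO}_F)$. The same power of $\gamma$ is then the class of $\alpha^{-1}$ in the subgroup $k(w)^\times / \Un(1)(\cO_F)$ of $C$. The group $\Un(1)(\cO_F)$ is finite. By the second part of Lemma \ref{lem_good_places}, we can therefore choose $w$ so that the order of $\gamma^{b-a}$ is divisible by a power of $l$ greater than $j$.

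Let $V_0 = \GL_m(\cO_{E_w})$, and let $V_1 \subset V_0$ be the subgroup where $\det \equiv 1 \bmod w$. As before, Lemma \ref{lem_norm_relation} gives a $k$-valued form $\varphi'$, fixed by $V_1$ and with the same properties as $\varphi_N$ away from $w$, whose trace to $V_0$ is $\rho_w^m \varphi_N$. Define $\Theta \in A(V_1(Q_N), k) \otimes_k k[C]$ by
\[ \Theta(x) = \sum_{g \in V_0 / V_1} \varphi'(x g) \, [\det x g]^{-1} \qquad (x \in H(\bA_F^\infty)). \]
The augmentation $k[C] \to k$ sends $\Theta$ to $\rho_w^m \varphi_N|_H$. Replacing $\varphi'$ by $U_i \varphi'$ in this formula replaces $\Theta$ by $\gamma^i U_i \Theta$. The relation $z \varphi' = 0$ thus becomes
\[ (\gamma^{b-a} U_b - c U_a) \Theta = 0. \]
By the choice of $w$, there is a ring homomorphism $k[\langle \gamma^{b-a} \rangle] \to k[t] / (t^{j+1})$ sending $\gamma^{b-a}$ to $1 + t$. Extend it to a $k[\langle \gamma^{b-a} \rangle]$-linear map on $k[C]$ by sending a set of coset representatives to $1$. This map lifts the augmentation. If $\sum_{i=0}^j y_i t^i$ is the image of the $\fn$-component of $\Theta$, then $y_0 = \rho_w^m f_N$ and $(z + t U_b) \sum_i y_i t^i = 0$. In other words, $z y_0 = 0$ and $z y_i = - U_b y_{i-1}$ for $1 \leq i \leq j$. It follows that
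\[ z^j y_j = (-1)^j \rho_w^m U_b^j f_N \quad \text{and} \quad z^{j+1} y_j = 0. \]
Since $\rho_w$ is invertible on $A(V_1(Q_N), k)_\fn$, this is hypothesis (2). Proposition \ref{prop_uniform} now gives $U_b^B f = 0$, contradicting (\ref{eqn_nonzero}). Theorem \ref{thm_ihara} is proved. \qed

\section{Congruences between automorphic forms}\label{sec_congruences}

Let $\pi$ be an automorphic representation of $G(\bA_F)$ which is trivial at infinity. In this section the $U_j$ are the Hecke operators of $\GL_n(E_\wv)$, and we write $I = I_n$ and $q = q_\wv$. We say that $\pi_v$ is \emph{ordinary, with unit roots} $\mu_1, \dots, \mu_n \in \Zlb^\times$, if $\pi_v^I$ contains a non-zero vector on which each $U_j$ acts by $\mu_1 \cdots \mu_j$. The Frobenius eigenvalues of $\rec^T(\pi_v)$ are then the numbers $q^{j-1} \mu_j$.

\begin{theorem}\label{thm_level_raising}
Suppose that $l \geq 2n$ and $\zeta_l \notin E$, and let $\fK^v$ be as in the introduction and sufficiently small. Let $\pi$ be an automorphic representation of $G(\bA_F)$, trivial at infinity, such that:
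\begin{enumerate}
\item $\pi^{\fK^v} \neq 0$, and $\rb_\iota(\pi)$ is generic.
\item $\pi_v$ is ordinary, with $\mu_i \equiv \mu_{i+1} \bmod \fm_{\Zlb}$ for some $i$.
\end{enumerate}
Then there is an automorphic representation $\pi'$ of $G(\bA_F)$, trivial at infinity, such that:
\begin{enumerate}
\item $(\pi')^{\fK^v} \neq 0$, and $\rb_\iota(\pi') \cong \rb_\iota(\pi)$.
\item $\pi'_v$ is ordinary, with $\mu'_i = \mu'_{i+1}$, and has no non-zero $\GL_n(\cO_{E_\wv})$-fixed vector.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $s$ be the transposition $(i, i+1)$. Let $P = MN$ be the standard parabolic subgroup whose Levi factor has Weyl group $\{1, s\}$, and let $\fp = I \cup I s I$ be the corresponding parahoric subgroup. The element $\omega = s t_i \in M$ normalizes $I \cap M$. Set $T_s = [I s I]$ and $W = [I \omega I]$. The operators $W$ and $U_j$ give the Hecke action of $\omega$ and $t_j$ on $N(\cO_{E_\wv})$-invariants, in the sense of \cite[\S 3.1]{Eme10}. We have
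\[ T_s^2 = (q-1) T_s + q, \qquad U_i = T_s W, \qquad W^2 = U_{i-1} U_{i+1}, \]
and the $U_j$ with $j \neq i$ commute with $T_s$ and $W$. These relations show that $Z = T_s W + W(T_s - q + 1)$ commutes with $T_s$ and $W$. On $\fp$-invariants it equals $(1 + T_s) W$.

Let $\cO$ now be the ring of integers of any sufficiently large finite extension of $\bQ_l$, with uniformizer $\lambda$, and let $\fm$ be the maximal ideal attached to $\pi$. For $J \in \{ I, \fp \}$, consider the $\cO$-valued functions on $G(F) \backslash G(\bA_F^\infty) / \fK^v J$, localized at $\fm$, and let $A_J$ be the largest direct summand on which all the $U_j$ with $j \neq i$ are invertible. Define
\begin{align*}
d : A_\fp \oplus A_\fp &\to A_I, & (f, g) &\mapsto f + W g, \\
d^\ast : A_I &\to A_\fp \oplus A_\fp, & f &\mapsto ((1 + T_s) f, (1 + T_s) W f).
\end{align*}

We claim that $d$ is injective modulo $\lambda$. The space $A_I / \lambda$ embeds in $\Ord_P \cA^{\fK^v}_\fm$, in such a way that $W$ acts as $\omega$. If $f + W g = 0$, then $f$ is fixed by $\GL_2(\cO_{E_\wv}) \subset M$ and by its conjugate under $\omega$, hence by $\SL_2(E_\wv)$. By Theorem \ref{thm_ihara} and the second part of Lemma \ref{lem_degenerate}, we get $f = g = 0$.

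We claim next that $d^\ast$ is surjective. Summation over the double quotient is a perfect pairing, for which the transpose of $[I g I]$ is $[I g^{-1} I]$ and the transpose of $1 + T_s$, viewed as the trace to level $\fp$, is the inclusion. So $d^\ast$ is the transpose of the analogue of $d$ in which $P$, $N(\cO_{E_\wv})$, $t_j$, $\omega$ are replaced by $P^-$, $N^- \cap I$, $t_j^{-1}$, $\omega^{-1}$, and $\fm$ by the ideal attached to $\rb_\fm^\vee \otimes \overline{\epsilon}^{1-n}$. This representation is again generic. So the analogue of $d$ is also injective modulo $\lambda$, and the claim follows.

Suppose that $d$ is surjective. Then so is
\[ d^\ast \circ d = \begin{pmatrix} q + 1 & Z \\ Z & (q+1) W^2 \end{pmatrix}, \]
and hence $D = (q+1)^2 W^2 - Z^2$ is invertible on $A_\fp$. As $D$ commutes with $d$, it is then invertible on $A_I$. Now consider the eigenvector in $A_I \otimes_\cO \Qlb$ which comes from $\pi$. Since $U_i \cdot W (T_s - q + 1) = q W^2$, the operators $W^2$ and $Z$ act on it by $\beta^2 \mu_i \mu_{i+1}$ and $\beta(\mu_i + q \mu_{i+1})$, where $\beta = \mu_1 \cdots \mu_{i-1}$. So $D$ acts by
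\[ - \beta^2 (\mu_i - \mu_{i+1}) (\mu_i - q^2 \mu_{i+1}), \]
which is not a unit. This is a contradiction.

The cokernel of $d$ is therefore a non-zero free $\cO$-module. The operators $T_s$, $W$ and $U_j$ act on it, with $T_s = -1$. Hence $U_i^2 = W^2 = U_{i-1} U_{i+1}$ there, and every $U_j$ is invertible. Any system of Hecke eigenvalues which occurs in this cokernel over $\Qlb$ comes from an automorphic representation $\pi'$ which satisfies (1) and is ordinary at $v$, with $\mu'_i = \mu'_{i+1}$.

Finally we show that $\pi'_v$ is ramified. If a discrete summand of the base change of $\pi'$ were not cuspidal, then by \cite{MW89} the Satake parameter of $\pi'$ would contain two entries of ratio $q_w$ at every unramified split place $w$. This is impossible, since $\rb_\iota(\pi')$ is generic. So the base change is a sum of unitary cuspidal representations, and $\pi'_v$ has a Whittaker model. An unramified representation with a Whittaker model is an irreducible principal series, so no two of its Frobenius eigenvalues have ratio $q$. But $q^i \mu'_{i+1} / q^{i-1} \mu'_i = q$.
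\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[AT]{AT}
C.~Anastassiades and J.~A. Thorne, \emph{Raising the level of automorphic representations of $\GL_{2n}$ of unitary type}, arXiv preprint (2019).

\bibitem[BLGGT14]{BLGGT14}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. (2) \textbf{179} (2014), 501--609.

\bibitem[BrH15]{BrH15}
C.~Breuil and F.~Herzig, \emph{Ordinary representations of $G(\bQ_p)$ and fundamental algebraic representations}, Duke Math. J. \textbf{164} (2015), 1271--1352.

\bibitem[BuH14]{BuH14}
C.~J. Bushnell and G.~Henniart, \emph{Langlands parameters for epipelagic representations of $\GL_n$}, Math. Ann. \textbf{358} (2014), 433--463.

\bibitem[Car12]{Car12}
A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012), 2311--2413.

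\bibitem[Car14]{Car14}
A.~Caraiani, \emph{Monodromy and local-global compatibility for $l = p$}, Algebra Number Theory \textbf{8} (2014), 1597--1646.

\bibitem[CHT08]{CHT08}
L.~Clozel, M.~Harris, and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008), 1--181.

\bibitem[DT94]{DT94}
F.~Diamond and R.~Taylor, \emph{Nonoptimal levels of mod $l$ modular representations}, Invent. Math. \textbf{115} (1994), 435--462.

\bibitem[EG23]{EG23}
M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi, \Gamma)$-modules and the existence of crystalline lifts}, Annals of Mathematics Studies, vol.~215, Princeton University Press, 2023.

\bibitem[EH14]{EH14}
M.~Emerton and D.~Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 655--722.

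\bibitem[Eme10]{Eme10}
M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010), 355--402.

\bibitem[Enn]{Enn}
J.~Enns, \emph{Multiplicities in the ordinary part of mod $p$ cohomology for $\GL_n(\bQ_p)$}, arXiv:1809.00278.

\bibitem[GG12]{GG12}
T.~Gee and D.~Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. \textbf{161} (2012), 247--303.

\bibitem[Her11]{Her11}
F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. \textbf{186} (2011), 373--434.

\bibitem[Kis08]{Kis08}
M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008), 513--546.

\bibitem[KW09]{KW09}
C.~Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009), 485--504.

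\bibitem[Lab11]{Lab11}
J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, On the stabilization of the trace formula, Int. Press, 2011, pp.~429--470.

\bibitem[LSZ22]{LSZ22}
D.~Loeffler, C.~Skinner, and S.~L. Zerbes, \emph{Euler systems for $\mathrm{GSp}(4)$}, J. Eur. Math. Soc. \textbf{24} (2022), 669--733.

\bibitem[MS21]{MS21}
J.~Manning and J.~Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. \textbf{379} (2021), 187--234.

\bibitem[MW89]{MW89}
C.~M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

\bibitem[Rib84]{Rib84}
K.~A. Ribet, \emph{Congruence relations between modular forms}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983), PWN, 1984, pp.~503--514.

\bibitem[Sch18]{Sch18}
P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 811--863.

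\bibitem[Swe]{Swe}
N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv preprint (2020).

\bibitem[Tho12]{Tho12}
J.~A. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu \textbf{11} (2012), 855--920. With an appendix by R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne.

\bibitem[Tho14]{Tho14}
J.~A. Thorne, \emph{Raising the level for $\GL_n$}, Forum Math. Sigma \textbf{2} (2014), e16.

\bibitem[Tho17]{Tho17}
J.~A. Thorne, \emph{A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. \textbf{285} (2017), 1--38.

\bibitem[Vig96]{Vig96}
M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l \neq p$}, Progress in Mathematics, vol.~137, Birkh\"auser, 1996.

\bibitem[Vig16]{Vig16}
M.-F. Vign\'eras, \emph{The right adjoint of the parabolic induction}, Arbeitstagung Bonn 2013, Progress in Mathematics, vol.~319, Birkh\"auser, 2016, pp.~405--425.

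\bibitem[Yan]{Yan}
X.~Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv preprint (2025).

\end{thebibliography}

\end{document}
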